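\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\x}{{\bf x}}
\newcommand{\kx}{k[\x]}
\newcommand{\kb}{\bar k}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\Spec}{\mathop{\rm Spec}\nolimits}
\newcommand{\Frac}{\mathop{\rm Frac}\nolimits}
\newcommand{\Pic}{\mathop{\rm Pic}\nolimits}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Quotients of affine three-space by the additive group in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
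\maketitle

\begin{abstract}
We prove that the invariants of a nontrivial action of the additive group on a polynomial ring in three variables form a polynomial ring in two variables, over every perfect field and over every field of characteristic at least five. This extends a theorem of Miyanishi to positive characteristic. The same holds, in any number of variables, for every two-dimensional ring of invariants of a connected group without characters.
\end{abstract}

\section{Introduction}

{\bf A. The quotient problem}\\

In what follows, $k$ is a field of characteristic $p\geq0$ with algebraic closure $\kb$. We put $\kx:=k[x_1,\ldots,x_n]$, $k(\x):=\Frac\kx$ and $\A^n:=\Spec\kx$. For a $k$-algebra $A$, we put $\bar A:=A\otimes_k\kb$, and we write $A=k^{[2]}$ if $A$ is a polynomial ring in two variables. A subring $A$ of a domain $B$ is {\it factorially closed} if every divisor in $B$ of a nonzero element of $A$ lies in $A$.

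An action of the additive group $\Ga$ on $\A^n$ is {\it free} if all its stabilizer group schemes are trivial. It is {\it proper and free} if the morphism $\Ga\times\A^n\to\A^n\times\A^n$, $(t,a)\mapsto(t\cdot a,a)$, is a closed immersion. It is a {\it translation} if it has the form $(x_1+t,x_2,\ldots,x_n)$ in suitable coordinates. The ring of invariants of a nontrivial action is factorially closed and has transcendence degree $n-1$. For $n=2$, it is generated by a coordinate, by Rentschler~\cite{Rentschler} and Miyanishi~\cite{M71}. The next case is the following.

\begin{problem}\label{prob}\rm
Let $\Ga$ act nontrivially on $\A^3$. Is $k[x_1,x_2,x_3]^{\Ga}=k^{[2]}$?
\end{problem}

For $p=0$, the answer is yes by a theorem of Miyanishi~\cite{M86}, on which much of the theory of $\Ga$-actions on $\A^3$ rests. Still for $p=0$, Bonnet~\cite{Bonnet} proved that the quotient map is surjective. Deveney-Finston~\cite{DF} proved that proper actions are translations, and Kaliman~\cite{Kaliman} proved the same for free actions. These proofs use complex topology. In fact, the quotient of any smooth contractible complex affine threefold by a nontrivial $\Ga$-action is smooth, by Kaliman-Saveliev~\cite{KS}.

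To our knowledge, Problem~\ref{prob} has remained open for every $p>0$, even if $k=\kb$. When $k=\kb$ and the quotient is known to be smooth, a positive answer follows from the work of Russell~\cite{Russell}. Sufficient conditions have also been given by P.~M.~S.~Sai Krishna, and actions peculiar to positive characteristic were constructed by Kuroda~\cite{Kuroda}. The recent extension of Weitzenb\"ock's theorem by Bunnett~\cite{Bunnett} concerns finite generation for linear actions. In Problem~\ref{prob}, finite generation is classical, and the difficulty lies in the possible singularities of the quotient.\\

{\bf B. Additive and differentially affine maps}\\

Edo-Kuroda~\cite{EK} singled out two classes of polynomial maps which are affine if $p=0$, but are much more numerous if $p>0$. These are the maps given by additive polynomials and constants, and the {\it differentially affine} maps, whose Jacobian matrix is constant. They controlled the second class by comparing the degree of a polynomial with the degrees of its partial derivatives \cite[Lemma~2.5]{EK}.

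Both classes matter for Problem~\ref{prob}. Additive polynomials give a free action on $\A^3$ which is not a translation (Example~\ref{ex:free}). A differentially affine map gives a $\Ga$-action with a singular quotient on a smooth factorial threefold which is universally homeomorphic to $\A^3$ (Example~\ref{ex:sandwich}). Hence, the \'etale topology of $\A^3$ cannot take the place of its complex topology. For $p=2$, the singular quotient is the spectrum of the {\it icosahedral ring}
$$
\cI:=\kb[u,v,w]/(u^2+v^3+w^5).
$$

As in Miyanishi's proof, our aim is to show that $\cI$ is the only possible exception, and then to exclude it. For the first step, we use the minimal model program of Fujino~\cite{Fujino} and Tanaka~\cite{Tanaka}, which needs no bound on the singularities. It replaces the theory of Miyanishi-Tsunoda~\cite{MT}. For the second step, the classical argument with the icosahedral covering works if $p\neq2,3,5$. In the three remaining characteristics, we compare degrees of partial derivatives instead (Lemma~\ref{lem:diff}), in an argument which resembles \cite[Lemma~2.5]{EK}.\\

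{\bf C. Main results}\\

Our first result answers Problem~\ref{prob}.

\begin{theorem}\label{thm:main}
Assume that $k$ is perfect or that $p\geq5$. Let $\Ga$ act nontrivially on $\A^3$, and put $A:=k[x_1,x_2,x_3]^{\Ga}$.

\noindent{\rm (i)} We have $A=k^{[2]}$.

\noindent{\rm (ii)} The morphism $\A^3\to\Spec A$ is flat and surjective.

\noindent{\rm (iii)} If the action is proper and free, then it is a translation.
\end{theorem}

If $k$ is imperfect and $p\in\{2,3\}$, then (i) shows only that $A$ becomes a polynomial ring over the perfect closure of $k$. We do not know whether $A=k^{[2]}$ in that case. Table~1 compares the two characteristics.

\begin{center}
$\Ga$-actions on $\A^3$ over a perfect field

\smallskip

\begin{tabular}{|l||c|c|}\hline
 & $p=0$ & $p>0$\\ \hline
the quotient is a plane & yes \cite{M86} & yes, Theorem~\ref{thm:main}\\ \hline
the quotient map is onto & yes \cite{Bonnet} & yes, Theorem~\ref{thm:main}\\ \hline
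proper and free $\Rightarrow$ translation & yes \cite{DF} & yes, Theorem~\ref{thm:main}\\ \hline
free $\Rightarrow$ translation & yes \cite{Kaliman} & no, Example~\ref{ex:free}\\ \hline
\end{tabular}

\medskip

Table 1
\end{center}

Part (i) is a special case of the next theorem. For linear actions of semisimple groups in characteristic zero, this theorem is due to Kempf~\cite{Kempf}.

\begin{theorem}\label{thm:group}
Assume that $k$ is perfect or that $p\geq5$. Let $G$ be a smooth connected affine algebraic $k$-group with no nontrivial character over $\kb$, acting on $\A^n$. If $\kx^G$ has transcendence degree two, then $\kx^G=k^{[2]}$.
\end{theorem}

Most of the proof does not involve the group. We call a $k$-subalgebra $A$ of $\kx$ {\it admissible} if it has the following properties:

\noindent(a) $\bar A$ is a finitely generated unique factorization domain (UFD) of dimension two;

\noindent(b) $\kb(\x)$ is separable over $\Frac\bar A$;

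\noindent(c) no prime divisor of $\A^n_{\kb}$ is mapped to a closed point of $\Spec\bar A$.

\begin{theorem}\label{thm:adm}
Assume that $k=\kb$, and let $A$ be an admissible subalgebra of $\kx$. Then $A=k^{[2]}$ or $A\simeq\cI$. The second case does not occur if $p\in\{2,3,5\}$.
\end{theorem}

Section~2 contains general facts on factorial affine surfaces. We apply them in Section~3 to obtain Theorem~\ref{thm:adm}. In Section~4, we derive Theorems~\ref{thm:group} and~\ref{thm:main}, and construct the two examples.

\section{Factorial affine surfaces}

In this section, $k$ is any field. Curves and surfaces are integral, and intersection numbers are computed over $k$.

Let $U$ be an affine surface which is {\it factorial}, i.e., whose coordinate ring is a UFD. We say that $U$ is {\it affine-ruled} if it contains an open subset isomorphic to $Z\times\A^1$ for some curve $Z$. A {\it completion} of $U$ is a normal $\Q$-factorial projective surface $V$ containing $U$ as an open subset. Since $U$ is affine, the {\it boundary} $D:=V\sm U$ has pure dimension one. We regard it as a reduced divisor.

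The completion is {\it good} if $V$ is regular along $D$ and $D$ has simple normal crossings. By resolution of singularities along the boundary, every projective surface containing $U$ as an open subset is dominated by a good completion. The completion is {\it negative} if $K_V+D$ is not pseudo-effective. Since push-forward preserves pseudo-effectivity, a completion which dominates a negative one is negative.

Let $V$ be a normal $\Q$-factorial projective surface, $B$ a reduced divisor on $V$, and $\mu:W\to V$ the minimal resolution. We denote strict transforms by a subscript $W$, and define the exceptional $\Q$-divisor $\Delta(B)$ by
$$
K_W+B_W+\Delta(B)=\mu^*(K_V+B).
$$
We shall establish the following statement.

\begin{proposition}\label{prop:rankone}
Let $U$ be a factorial affine surface which has a negative completion and is not affine-ruled. Then $U$ has a completion $V$, with boundary $D$, such that:

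\noindent{\rm (i)} $V$ has Picard number one and $-(K_V+D)$ is ample;

\noindent{\rm (ii)} every exceptional curve over a point of $D$ has coefficient less than $1$ in $\Delta(D)$.
\end{proposition}

{\bf A. The minimal resolution}\\

The lemmas of this subsection are standard in the theory of surface pairs (cf.~\cite[Chapter~3]{Kollar}). We include proofs, since $k$ is arbitrary and we do not assume that $(V,B)$ is log canonical.

For a curve $E$ on $W$, put $d(E):=\dim_kH^0(E,\cO_E)$. Intersection numbers of divisors with $E$, and degrees of closed points of $E$, are multiples of $d(E)$. By adjunction, either $(K_W+E)\cdot E\geq0$, or $(K_W+E)\cdot E=-2d(E)$. In the latter case $H^1(E,\cO_E)=0$, and we say that $E$ has {\it genus zero}. If $E$ is exceptional, then $K_W\cdot E\geq0$ by minimality. Hence, $E^2\leq-2d(E)$ for an exceptional curve of genus zero.

\begin{lemma}\label{lem:compare}
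The divisor $\Delta(B)$ is effective. Let $Z$ be an effective exceptional $\Q$-divisor such that $(K_W+B_W+Z)\cdot E\geq0$ for each component $E$ of $Z$. Then $Z\leq\Delta(B)$.
\end{lemma}

\begin{proof}
Recall that if some curves have a negative definite intersection matrix, then a combination of them which has degree $\leq 0$ on each of them is effective. This applies to $\Delta(B)$, because $K_W+B_W$ has degree $\geq 0$ on each exceptional curve.

Write $\Delta(B)=\Delta'+\Delta''$, where $\Delta'$ is the part carried by the components of $Z$. For such a component $E$, we have $(\Delta'-Z)\cdot E\leq-\Delta''\cdot E\leq0$. Hence, $\Delta'\geq Z$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $C$ be a curve on $V$, and $D'$ a reduced divisor which does not contain $C$. If $C\cap D'$ has at least two points, then $(K_V+C+D')\cdot C\geq0$.
\end{lemma}

\begin{proof}
Put $B:=C+D'$, and take $Q\in C\cap D'$. Suppose that $C_W$ and $D'_W$ do not meet over $Q$. Then they are joined by a path of distinct exceptional curves over $Q$. Each curve $E$ of the path meets both of its neighbours with intersection number at least $d(E)$. So Lemma~\ref{lem:compare} applies to the sum of these curves.

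In every case, $C_W$ therefore meets over $Q$ a component of the effective divisor $D'_W+\Delta(B)$ of coefficient at least $1$. Since there are two such points $Q$, we get
$$
(K_V+B)\cdot C=(K_W+C_W)\cdot C_W+(D'_W+\Delta(B))\cdot C_W\geq-2d(C_W)+2d(C_W).\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:chain}
Let $D$ be a curve on $V$, and put $E_0:=D_W$. Let $Q\in D$ be a non-regular point of $V$ such that all the curves over $Q$ have coefficient less than $1$ in $\Delta(D)$. Then these curves have genus zero, and can be numbered $E_1,\ldots,E_s$ so that
$$
d(E_i)=E_{i-1}\cdot E_i=d_Q\qquad(i=1,\ldots,s)
$$
for an integer $d_Q$, with no other intersections among $E_0,\ldots,E_s$. The coefficient of $E_1$ in $\Delta(D)$ is $1-1/m_Q$, where $m_Q:=\det(-E_i\cdot E_j/d_Q)_{1\leq i,j\leq s}\geq2$.
\end{lemma}

\begin{proof}
Let $E_1,\ldots,E_j$ be distinct curves over $Q$ such that $E_i$ meets $E_{i-1}$ for $i=1,\ldots,j$. Put $Z:=E_1+\cdots+E_j$. The inequality of Lemma~\ref{lem:compare} holds for $E_1,\ldots,E_{j-1}$. Since $Z\not\leq\Delta(D)$, it fails for $E_j$. This means that $E_j$ has genus zero and
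\begin{equation}\label{eq:in}
(E_0+\cdots+E_{j-1})\cdot E_j=d(E_j).
\end{equation}
As $\mu^{-1}(Q)$ is connected, every curve over $Q$ ends such a path, and so has genus zero.

Let $Y$ be the sum of the exceptional curves outside $Z$ which meet $E_j$. For a component $E$ of $Y$, we have
$$
(K_W+E_0+Z+\tfrac12Y)\cdot E\geq(K_W+E)\cdot E-\tfrac12E^2+E_j\cdot E\geq0.
$$
If $Y\cdot E_j\geq2d(E_j)$, then Lemma~\ref{lem:compare} applies to $Z+\frac12Y$, which is absurd. Hence, either $Y=0$, or $Y$ is a single curve with $Y\cdot E_j=d(E_j)$. Together with (\ref{eq:in}), this gives the first assertion.

Let $e_i$ be the coefficient of $E_i$ in $\Delta(D)$. On $E_1,\ldots,E_s$, the divisor $\sum_{i\geq1}(1-e_i)E_i$ has the same degrees as $K_W+E_0+\cdots+E_s$, namely $0,\ldots,0,-d_Q$. Cramer's rule yields $1-e_1=1/m_Q$. Finally, $m_Q\geq2$ because $E_i^2\leq-2d_Q$ for all $i\geq 1$.
\end{proof}

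{\bf B. Contractions}\\

We use the following form of the minimal model program. It is due to Fujino~\cite{Fujino} over the complex numbers, and to Tanaka over any field.

\begin{theorem}[{\cite[Theorem~1.1]{Tanaka}}]\label{thm:mmp}
Let $V_0$ be a normal $\Q$-factorial projective surface, and $D_0$ a reduced divisor such that $K_{V_0}+D_0$ is not pseudo-effective. Then there are birational morphisms $V_0\to V_1\to\cdots\to V_l$ of normal $\Q$-factorial projective surfaces with the following properties, where $D_i$ is the push-forward of $D_0$.

\noindent{\rm (i)} The exceptional set of $V_i\to V_{i+1}$ is a curve $C_i$ with $(K_{V_i}+D_i)\cdot C_i<0$.

\noindent{\rm (ii)} There is a morphism $\phi:V_l\to Z$ of relative Picard number one such that $\dim Z\leq1$, $\phi_*\cO_{V_l}=\cO_Z$, and $-(K_{V_l}+D_l)$ is $\phi$-ample.
\end{theorem}

Let $g_i:V_i\to V_{i+1}$ be the $i$-th morphism. Since $C_i^2<0$, we have
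\begin{equation}\label{eq:step}
K_{V_i}+D_i=g_i^*(K_{V_{i+1}}+D_{i+1})+a_iC_i\quad\text{with }a_i>0.
\end{equation}
Assume that $V_i$ is a negative completion of a factorial affine surface $U_i$, with boundary $D_i$. Then $U_i\sm C_i$ is affine and factorial, and it is an open subset of $V_{i+1}$. Its complement has pure dimension one, so it equals $D_{i+1}$. By (\ref{eq:step}), $V_{i+1}$ is a negative completion of $U_i\sm C_i$.

\begin{lemma}\label{lem:fibration}
Let $V$ be a completion of $U$ with boundary $D$, and let $\phi:V\to Z$ be a surjective morphism to a curve. If $K_V+D$ has negative degree on the generic fibre, then $U$ is affine-ruled.
\end{lemma}

\begin{proof}
By Stein factorization, we may assume that $\phi_*\cO_V=\cO_Z$. The generic fibre $F$ is then a regular projective curve over $K:=k(Z)$ with $H^0(F,\cO_F)=K$. It meets $D$, since $U$ is affine. From $\deg_K(K_F+D|_F)<0$, we get $\deg_KK_F=-2$ and $\deg_KD|_F=1$. Thus $F\sm D\simeq\A^1_K$, and this isomorphism spreads out over an open subset of $Z$.
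\end{proof}

\begin{lemma}\label{lem:unit}
Let $U$ be a factorial affine surface with a negative completion. If $U$ has a unit $f$ which is transcendental over $k$, then $U$ is affine-ruled.
\end{lemma}

\begin{proof}
Take a negative good completion $V_0$ on which $f$ defines a morphism to $\PP^1$, and apply Theorem~\ref{thm:mmp}. We show by induction that $f$ defines a morphism on each $V_i$.

Assume this for $V_i$. Since $f$ is a unit outside $D_i$, the fibres over $0$ and $\infty$ lie in $D_i$. Suppose that $C_i$ dominates $\PP^1$. Let $D'$ be the sum of the components of $D_i$ other than $C_i$. Then $C_i$ meets $D'$ over $0$ and over $\infty$. Since $C_i^2<0$, Lemma~\ref{lem:two} gives
$$
(K_{V_i}+D_i)\cdot C_i\geq(K_{V_i}+C_i+D')\cdot C_i\geq0,
$$
a contradiction. Hence, $f$ contracts $C_i$ and descends to $V_{i+1}$.

It follows that the Picard number of $V_l$ is at least two. So $Z$ is a curve, and Lemma~\ref{lem:fibration} shows that an open subset of $U$ is affine-ruled.
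\end{proof}

We can now prove Proposition~\ref{prop:rankone}. Apply Theorem~\ref{thm:mmp} to a negative good completion $V_0$ of $U$. Suppose that $C_i\not\subset D_i$ for some $i$, and take the least such $i$. Then $V_{i+1}$ is a negative completion of $U\sm C_i$. An equation of $C_i\cap U$ is a transcendental unit on $U\sm C_i$, so $U$ is affine-ruled by Lemma~\ref{lem:unit}. This is excluded.

Therefore, only boundary curves are contracted, and $V:=V_l$ is a completion of $U$ with boundary $D:=D_l$. By Lemma~\ref{lem:fibration}, $Z$ is a point. This gives (i). Near $D$, the morphism $g:V_0\to V$ is a resolution, and so it factors through the minimal one. By (\ref{eq:step}), each $g$-exceptional curve has a positive coefficient $a$ in $K_{V_0}+D_0-g^*(K_V+D)$. If this curve appears on the minimal resolution, then its coefficient in $\Delta(D)$ is $1-a$. This gives (ii).

\section{Admissible subalgebras}

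In this section, $A$ is an admissible subalgebra of $\kx$, and $\pi:\A^n\to S:=\Spec A$ is the induced morphism. We work under one of the following hypotheses:

\noindent(H1) $k=\kb$;

\noindent(H2) $k$ is separably closed, $p\geq5$, $A$ is a UFD, and $S$ is smooth.

\noindent The second one serves only for imperfect fields. The units of $\bar A$ are constant, since $\bar A\subset\kb[\x]$. By (b), the surface $S_{\kb}$ is separably unirational. So it is rational, by the theorem of Castelnuovo and Zariski~\cite{Zariski}. Subsections A to C are devoted to the following result.

\begin{proposition}\label{prop:dichotomy}
Either $A=k^{[2]}$ or $\bar A\simeq\cI$.
\end{proposition}

{\bf A. Two uses of separability}\\

\begin{lemma}\label{lem:negative}
Every good completion $V$ of $S$ is negative.
\end{lemma}

\begin{proof}
Let $D$ be the boundary, $\Sigma$ the finite set of non-smooth points of $S$, and $H:=\PP^n\sm\A^n$. By (c), there is an open subset $\Omega\subset\PP^n$, whose complement has codimension at least two and contains $\pi^{-1}(\Sigma)$, on which $\pi$ defines a morphism $\Omega\to V$. Since $k$ is infinite, we can choose a $k$-line $\ell\subset\Omega$, not contained in $H$, such that $\pi|_\ell$ is not constant. By (b), we may also require $d\pi$ to have rank two at the generic point of $\ell$.

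The curve $\ell\sm H$ is mapped into $S\sm\Sigma$. The point $\ell\cap H$ is mapped to a $k$-point of $D$, where $V$ and the components of $D$ are regular, and hence smooth. Thus $\Omega^1_V(\log D)$ is locally free near $\pi(\ell)$, with determinant $\cO(K_V+D)$. As $\pi^{-1}(D)\subset H$, pulling back forms gives an injection
$$
\pi^*\Omega^1_V(\log D)|_\ell\longrightarrow\Omega^1_{\PP^n}(\log H)|_\ell\simeq\cO_\ell(-1)^{\oplus n}.
$$
Hence, $(K_V+D)\cdot\pi_*\ell\leq-2$.

On the other hand, an effective Cartier divisor on $V$ pulls back to an effective divisor on $\Omega$, since $\pi$ is dominant. The corresponding line bundle is $\cO_\Omega(e)$ with $e\geq0$. So $\pi_*\ell$ is nef, and $K_V+D$ is not pseudo-effective.
\end{proof}

For $k=\kb$, the next lemma follows from Miyanishi's characterization of the plane~\cite{M75}. Our proof adapts an argument of Russell-Sathaye~\cite{RS}.

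\begin{lemma}\label{lem:plane}
If $S$ is affine-ruled, then $A=k^{[2]}$.
\end{lemma}

\begin{proof}
Since $A$ is a UFD, we have $A_h=R[s]$ for some $h\in A\sm\{0\}$, a one-dimensional domain $R$ and a variable $s$. The unit $h$ lies in $R$. Hence, $A_0:=A\cap R$ is a normal ring with $(A_0)_h=R$. Restriction to a suitable line of $\A^n$ embeds $A_0$ in $k[t]$. By L\"uroth's theorem, $A_0=k[f]$ for some $f$. Thus,
\begin{equation}\label{eq:generic}
A\otimes_{k[f]}k(f)=k(f)[s].
\end{equation}
For $c\in\kb$, a factor of $f-c$ in $\bar A$ has degree zero in $s$. So it belongs to $\bar A\cap\kb(f)$, which equals $\kb[f]$ because the units of $\bar A$ are constant. Therefore, $f-c$ is prime in $\bar A$. In other words, the fibres of $f:S\to\A^1$ over closed points are geometrically integral.

By (b), the form $df\wedge ds$ on $\A^n$ is nonzero for every $s\in A$ satisfying (\ref{eq:generic}). Choose such an $s$ for which the largest degree of a coefficient of this form is minimal. Suppose that $A\neq k[f,s]$. Then there are $a\in A\sm k[f,s]$ and an irreducible $P\in k[f]$ with $Pa\in k[f,s]$. This shows that the class of $s$ in $A/PA$ is algebraic over $\kappa:=k[f]/(P)$. Since $A/PA$ is geometrically integral over $\kappa$, this class lies in $\kappa$. So $s=b+Ps'$ with $b\in k[f]$ and $s'\in A$. Then $s'$ satisfies (\ref{eq:generic}), and $df\wedge ds=P\,df\wedge ds'$ contradicts the choice of $s$.
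\end{proof}

{\bf B. The shape of the boundary}\\

The {\it determinant} of a chain of curves $E_1,\ldots,E_s$ is $\det(-E_i\cdot E_j)$. That of the empty chain is $1$.

\begin{lemma}\label{lem:star}
Assume that $S$ is not affine-ruled. Then $S$ has a good completion $X$ whose boundary consists of a curve $E_0$ and three disjoint nonempty chains, each attached to $E_0$ at one end. All these curves are isomorphic to $\PP^1_k$ and cross at $k$-points. The curves of the chains have self-intersection at most $-2$, and the determinants $m_1,m_2,m_3$ of the chains satisfy $\sum1/m_i>1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:negative}, $S$ has a completion $V$ with boundary $D$ as in Proposition~\ref{prop:rankone}. Two distinct components of $D$ would be numerically proportional. Numerical and linear equivalence agree on a resolution of the rational surface $V_{\kb}$, so this would give a nonconstant unit of $\bar A$. Hence, $D$ is irreducible.

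Let $X\to V$ be the minimal resolution of the non-regular points $Q_1,\ldots,Q_r$ of $V$ lying on $D$, and let $E_0$ be the strict transform of $D$. By Lemma~\ref{lem:chain}, the boundary of $X$ consists of $E_0$ and $r$ chains, and
$$
0>(K_V+D)\cdot D=(K_X+E_0)\cdot E_0+\sum_{i=1}^rd_i(1-1/m_i),
$$
where $d_i:=d_{Q_i}$ and $m_i:=m_{Q_i}\geq2$. In particular, $E_0$ has genus zero.

A line of $\A^n$ on which $\pi$ is not constant gives a morphism $\PP^1_k\to X$ sending $\infty$ to the boundary. So some boundary curve $E$ has a $k$-point, and $d(E)=1$. If $E\neq E_0$, then some $d_i$ is $1$; note that $d(E_0)$ divides every $d_i$. In either case $d(E_0)=1$, and
\begin{equation}\label{eq:platonic}
\sum_{i=1}^rd_i(1-1/m_i)<2.
\end{equation}
Thus $r\leq3$ and $d_i\leq3$. Under (H2), $d_i$ is a power of $p\geq5$. So $d_i=1$ under both hypotheses. Each boundary curve is now a Gorenstein curve of genus zero with field of constants $k$, that is, an integral conic. Under (H1) or (H2), it is isomorphic to $\PP^1_k$. Hence, $X$ is a good completion, and it is smooth along the boundary. Since $X_{\kb}$ is normal and rational, we have $H^1(X,\cO_X)=0$.

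It remains to exclude $r\leq2$, in which case the whole boundary is a chain. We recall the classical argument, which goes back to Gizatullin. The chain is not negative definite, since $D^2>0$. After contracting some $(-1)$-curves in it, it therefore contains a curve $B$ with $B^2\geq0$. We arrange that $B^2=0$ by blowing up nodes of the chain on $B$, beginning with any $k$-point if $B$ is the whole chain.

Suppose that $B$ has two neighbours. Blowing up one of its nodes and contracting the strict transform of $B$ produces a new $0$-curve in its place, and changes the self-intersections of the neighbours by $-1$ and $+1$. By repeating this, we can turn either neighbour into a $0$-curve. So we may assume that $B$ is an end of the chain.

Denote the resulting completion by $X'$, and its boundary by $D'$. As $H^1(X',\cO_{X'})=0$, the system $|B|$ is a pencil without base points. Moreover, $(K_{X'}+D')\cdot B\leq-1$. By Lemma~\ref{lem:fibration}, $S$ is affine-ruled, a contradiction. Hence $r=3$, and (\ref{eq:platonic}) reads $\sum1/m_i>1$.
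\end{proof}

{\bf C. The equation of the surface}\\

In view of Lemmas~\ref{lem:plane} and~\ref{lem:star}, Proposition~\ref{prop:dichotomy} results from the next lemma.

\begin{lemma}\label{lem:E8}
If $S$ has a completion $X$ as in Lemma~\ref{lem:star}, then $\bar A\simeq\cI$.
\end{lemma}

\begin{proof}
The description of $X$ is stable under extension of scalars, so we may assume that $k=\kb$.

{\it Step 1: the boundary.} Let $W$ be the minimal resolution of $X$. The smooth locus of $S$ has trivial Picard group and constant units. So $\Pic W$ is freely generated by the boundary curves and the curves over the singular points of $S$. This lattice is unimodular, since $W$ is rational. It is the orthogonal sum of the boundary lattice and of one negative definite lattice for each singular point. Hence, all these lattices are unimodular, and the boundary lattice contains a vector of positive square.

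Let $q_i$ be the determinant of the $i$-th chain with the curve meeting $E_0$ removed. Then $0<q_i<m_i$. The projection of $E_0$ orthogonally to the three chains has square $E_0^2+\sum q_i/m_i$, which must be positive. Unimodularity gives
$$
m_1m_2m_3E_0^2+q_1m_2m_3+q_2m_1m_3+q_3m_1m_2=1.
$$
So the $m_i$ are pairwise coprime. As $\sum1/m_i>1$, they are $2,3,5$. Reduction modulo $2$, $3$ and $5$ yields $q_1=q_2=q_3=1$, and then $E_0^2=-1$. Therefore, the chains are single curves, of self-intersections $-2,-3,-5$.

Contract $E_0$, then the first of these curves, and then the second. We obtain a completion $Y$ of $S$ which is smooth along its boundary $\Gamma$. The curve $\Gamma$ is rational, with one ordinary cusp. We have $\Gamma^2=-5+1+1+4=1$, and so $K_Y\cdot\Gamma=-1$.

{\it Step 2: the singularities.} If $S$ were smooth, then $Y$ would be a smooth rational surface with $\Pic Y=\Z\Gamma$ and $K_Y=-\Gamma$. This contradicts Noether's formula, which gives $K_Y^2=9$. So $S$ has a singular point $P$.

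Since $\Gamma$ is nef and $K_Y\cdot\Gamma<0$, we have $H^0(Y,K_Y)=0$. By duality, $H^2(Y,\cO_Y)=0$. Let $\nu:Y'\to Y$ be a resolution. Since $H^1(Y',\cO_{Y'})=0$, the Leray spectral sequence gives $H^1(Y,\cO_Y)=0$ and $R^1\nu_*\cO_{Y'}=0$. Thus $P$ is a rational singularity.

By Lipman~\cite[\S\S14--17]{Lipman}, the class group of the completed local ring of a rational surface singularity is the cokernel of the intersection matrix of the exceptional curves. By Step~1, $\widehat\cO_{S,P}$ is therefore a UFD.

{\it Step 3: generators.} The line bundle $L:=\cO_\Gamma(\Gamma)$ has degree one, so $H^1(\Gamma,L^j)=0$ for $j\geq1$. From the exact sequences
$$
0\to\cO_Y((j-1)\Gamma)\to\cO_Y(j\Gamma)\to L^j\to0,
$$
we get $H^1(Y,\cO_Y(j\Gamma))=0$ for $j\geq0$. Hence, the graded ring of $A$ for the filtration by pole order along $\Gamma$ is $\bigoplus_{j\geq0}H^0(\Gamma,L^j)$. By the Weierstrass form of a cuspidal curve, this ring is $k[u,v,w]/(u^2+v^3)$, where $u,v,w$ have weights $3,2,1$. Lifting the generators and the relation, we obtain
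\begin{equation}\label{eq:Phi}
A\simeq k[u,v,w]/(\Phi),\qquad\Phi=u^2+v^3+(\text{terms of weight at most }5).
\end{equation}
The shape (\ref{eq:Phi}) is preserved if we add to a variable a polynomial of smaller weight. All the substitutions below are of this kind.

{\it Step 4: normal form.} Move $P$ to the origin, so that $\Phi$ has no constant or linear term. A nonzero linear form $l$ does not lie in the square of the maximal ideal of $\widehat\cO_{S,P}$. So it is irreducible there, and hence prime. Consequently, the restriction of $\Phi$ to the plane $l=0$ is an irreducible power series. In particular, its lowest homogeneous part is a power of a linear form.

If the quadratic part of $\Phi$ were not a square, its restriction to some plane would have two non-proportional linear factors. So it is $(u+\alpha v+\beta w)^2$, and we may assume that it is $u^2$. On the plane $u=0$, the lowest part of $\Phi$ is a cubic form containing $v^3$. So it is $(v+\gamma w)^3$, and we may assume that $\gamma=0$. Now
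$$
\Phi=u^2+auw^2+bw^4+v^3+cvw^3+ew^5\qquad(a,b,c,e\in k).
$$
Suppose that $T^2+aT+b$ has a simple root. By Hensel's lemma, $T^2+aT+b+ew$ has a root $\theta\in k[[w]]$. Then $u-\theta w^2$ is a proper factor of $\Phi(u,0,w)$, which is impossible. So $u^2+auw^2+bw^4$ is a square, and we may assume that $a=b=0$.

If $c\neq0$, then $wT^3+cT+e$ has a root $\theta\in k[[w]]$, and $v-\theta w^2$ is a proper factor of $\Phi(0,v,w)$. Hence, $c=0$. Finally, $e\neq0$ since $\Phi(0,v,w)$ is irreducible. After scaling $w$, we get $\Phi=u^2+v^3+w^5$.
\end{proof}

{\bf D. Degrees of partial derivatives}\\

The following lemma finishes the proof of Theorem~\ref{thm:adm}.

\begin{lemma}\label{lem:diff}
If $k=\kb$ and $p\in\{2,3,5\}$, then $A\not\simeq\cI$.
\end{lemma}

\begin{proof}
Otherwise, $A=k[f,g,h]$ with nonconstant $f,g,h$ such that $f^a+g^b+h^p=0$, where $\{a,b,p\}=\{2,3,5\}$. A common prime factor of $f$ and $g$ in $\kx$ would divide $h$, contrary to (c). So $f$ and $g$ are coprime. For each $i$, we have
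$$
af^{a-1}\frac{\partial f}{\partial x_i}=-bg^{b-1}\frac{\partial g}{\partial x_i}.
$$
Here $a,b\geq2$ are prime to $p$. If one of the two derivatives is nonzero, then so is the other. In that case, $g$ divides $\partial f/\partial x_i$ and $f$ divides $\partial g/\partial x_i$. This gives $\deg g<\deg f<\deg g$, which is absurd. Hence, $df=dg=0$, and $d\pi$ has rank at most one. This contradicts (b).
\end{proof}

\section{Rings of invariants}

{\bf A. Groups without characters}\\

Let $G$ be as in Theorem~\ref{thm:group}, and assume that $A:=\kx^G$ has transcendence degree two. Recall that the formation of $A$ commutes with extension of the base field.

\begin{lemma}\label{lem:inv}
The algebra $A$ is admissible, and is factorially closed in $\kx$.
\end{lemma}

\begin{proof}
Since $A=\bar A\cap\kx$, we may assume that $k=\kb$. The connected group $G$ fixes each irreducible factor of a nonzero invariant up to a scalar. As $G$ has no nontrivial character, these factors are invariant. So $A$ is factorially closed, and is therefore a UFD.

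In the same way, the numerator and the denominator of an invariant fraction in lowest terms are invariant. Hence, $\Frac A=k(\x)^{G(k)}$. A field is separable over the fixed field of any group of automorphisms, so (b) holds. By Zariski's finiteness theorem, the intersection of a normal affine $k$-domain with a subfield of transcendence degree at most two over $k$ is finitely generated, in any characteristic \cite[Chapter~V]{Nagata}. This applies to $A=\kx\cap\Frac A$, and gives (a).

Let $q\in\kx$ be irreducible with $q\kx\cap A\neq0$. Then $q\in A$ and $q\kx\cap A=qA$, because $A$ is factorially closed. This ideal has height one, so (c) holds.
\end{proof}

Next, we give the algebraic form of the classical covering argument.

\begin{lemma}\label{lem:klein}
If $k=\kb$ and $p\neq2,3,5$, then no factorially closed subalgebra of $\kx$ is isomorphic to $\cI$.
\end{lemma}

\begin{proof}
Let $k[f,g,h]$ be such a subalgebra, with $f^2+g^3+h^5=0$. The elements $f,g,h$ are pairwise non-associate primes of this subalgebra, and hence of $\kx$.

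Klein's icosahedral forms are pairwise coprime square-free binary forms $F_{30}$, $F_{20}$, $F_{12}$ of the indicated degrees, normalized so that $F_{30}^2+F_{20}^3+F_{12}^5=0$. The map $j:=F_{20}^3/F_{12}^5:\PP^1\to\PP^1$ is a Galois covering of degree $60$. It is ramified only over $-1,0,\infty$, with indices $2,3,5$.

Put $r:=g^3/h^5$, so that $r+1=-f^2/h^5$. Adjoin to $k(\x)$ a solution $\theta$ of $j(\theta)=r$. We get a Galois extension of degree dividing $60$. By Abhyankar's lemma, it is unramified at every prime divisor of $\A^n$. By purity of the branch locus, it defines an \'etale covering of $\A^n$. But $\A^n$ has no nontrivial connected \'etale Galois covering whose degree is invertible in $k$ (see \cite[Expos\'es X and XIII]{SGA1} for these three facts). So $\theta=a/b$ with coprime $a,b\in\kx$.

Comparing the denominators of $j(\theta)$ and $r$, we see that $h$ is a constant multiple of $F_{12}(a,b)$. This is a product of twelve pairwise non-proportional linear combinations of $a$ and $b$. At most one of them is constant, since $\theta\notin k$. This contradicts the irreducibility of $h$.
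\end{proof}

We now prove Theorem~\ref{thm:group}. By Lemma~\ref{lem:inv}, Theorem~\ref{thm:adm} and Lemma~\ref{lem:klein}, we have $\bar A=\kb^{[2]}$. By Kambayashi~\cite{Kambayashi}, an algebra which becomes a polynomial ring in two variables over a separable algebraic extension of $k$ is itself such a ring. Thus, we may assume that $k$ is separably closed.

If $k$ is perfect, we are done. Otherwise, $p\geq5$. The ring $A$ is a UFD by Lemma~\ref{lem:inv}, and $\Spec A$ is smooth since $\bar A=\kb^{[2]}$. So (H2) holds. As $\cI$ is not regular, Proposition~\ref{prop:dichotomy} gives $A=k^{[2]}$.\\

{\bf B. Three variables}\\

Let us prove Theorem~\ref{thm:main}. Part (i) is the case $G=\Ga$, $n=3$ of Theorem~\ref{thm:group}. Write $A=k[f,g]$, $K:=\Frac A$ and $S:=\Spec A$. We use the standard fact that $\kx\otimes_AK=K[s]$ for some $s$, which holds for nontrivial $\Ga$-actions in any characteristic \cite[Chapter~I, \S1]{M78}.

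For (ii), we may assume that $k=\kb$. By (c), all the nonempty closed fibres of $\A^3\to S$ have dimension one. Since both varieties are smooth, the morphism is flat. To prove surjectivity, we use the Gersten complex of a variety $X$,
$$
K_2(k(X))\longrightarrow\bigoplus_{{\rm codim}\,Y=1}k(Y)^\times\longrightarrow\bigoplus_{{\rm codim}\,Y=2}\Z ,
$$
whose maps are given by tame symbols and by divisors. It is exact in the middle if $X$ is an affine space \cite[Proposition~8.6]{Rost}.

Suppose that a closed point of $S$ is not in the image. We may assume that it is $f=g=0$. Since $A$ is factorially closed, every prime element of $A$ is prime in $\kx$. So $f=0$ defines a prime divisor $Y_0$ of $\A^3$, and $g$ is a unit on $Y_0$. By exactness, there is $\xi\in K_2(k(\x))$ whose tame symbol is $g$ along $Y_0$, and $1$ along all the other prime divisors of $\A^3$. In particular, $\xi$ is unramified at every closed point of $\Spec K[s]$. By Milnor's exact sequence \cite[Theorem~2.3]{Milnor}, $\xi$ comes from an element $\xi_0$ of $K_2(K)$.

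As primes of $A$ stay prime in $\kx$, the tame symbol of $\xi_0$ is $g$ along the line $f=0$ of $S$, and $1$ along all the other curves of $S$. But the divisor of $g$ on this line is not zero. This contradicts the fact that the sequence above is a complex for $X=S$, and (ii) follows.

For (iii), the morphism $\Ga\times\A^3\to\A^3\times_S\A^3$ is a closed immersion. Over $K$, it is a closed immersion of $\A^2_K$ into $\A^2_K$, and hence an isomorphism. So its ideal is a torsion $A$-module. It is zero, because $\kx\otimes_A\kx$ is flat over $A$. By (ii), $\A^3$ is therefore a $\Ga$-torsor over $S\simeq\A^2$. Such a torsor over an affine scheme is trivial, which proves (iii).\\

{\bf C. Two examples}\\

Assume that $k=\kb$ and $p>0$. The first example is elementary, and we make no claim of novelty for it.

\begin{example}\label{ex:free}\rm
Let $\Ga$ act on $k[x,y,z]$ by
$$
(x+t-z^{p-1}t^p,\ y+zt,\ z).
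$$
This is an action, because $t-z^{p-1}t^p$ and $zt$ are additive in $t$. These two polynomials generate the ideal $(t)$ of $k[z,t]$, so the action is free.

The polynomial $h:=zx+y^p-y$ is invariant. After inverting $z$, the ring of invariants is $k[z^{\pm1},h]$. Since $h$ is not constant modulo $z$, the ring of invariants is $k[z,h]$. The fibre $z=h=0$ consists of $p$ disjoint lines. Hence, the action is not a translation.
\end{example}

\begin{example}\label{ex:sandwich}\rm
Over $k[\epsilon]/(\epsilon^p)$, the automorphism $(x+\epsilon y^{2p},y-\epsilon x^p)$ has the identity as its Jacobian matrix. We combine it with the translation $t\mapsto t+\epsilon$, and take invariants. That is, we let $C$ be the kernel of the derivation
$$
\delta:=y^{2p}\frac{\partial}{\partial x}-x^p\frac{\partial}{\partial y}+\frac{\partial}{\partial t}
$$
of $k[x,y,t]$. It contains
$$
X:=x^p,\quad Y:=y^p,\quad T:=t^p,\quad u:=x-tY^2,\quad v:=y+tX.
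$$
The elements $1,t,\ldots,t^{p-1}$ span $k[x,y,t]$ over $k[X,Y,T,u,v]$. They are linearly independent over $C$, since $\delta(t)=1$. Hence, $C=k[X,Y,T,u,v]$, and $k[x,y,t]$ is free over $C$. So $\Spec C$ is smooth, and $\A^3\to\Spec C$ is a universal homeomorphism.

The translations in $t$ commute with $\delta$, and define a $\Ga$-action on $C$. Its ring of invariants $C\cap k[x,y]$ contains $F:=x^{p+1}+y^{2p+1}=uX+vY^2$. The ring
$$
A:=k[X,Y,F]\simeq k[X,Y,Z]/(Z^p-X^{p+1}-Y^{2p+1})
$$
is a UFD, as the three exponents are pairwise coprime~\cite{Samuel}. The field $k(x,y)$ has degree $p$ over $\Frac A$, and $\delta$ does not vanish on it. So $C^{\Ga}\subset\Frac A$. Since $C^{\Ga}$ is integral over $A$, we get $C^{\Ga}=A$. This ring is singular, and it is isomorphic to $\cI$ when $p=2$.

Finally, $C$ is a UFD. Indeed, the relations
$$
u^p=X-TY^{2p},\qquad v^p=Y+TX^p,\qquad F=uX+vY^2
$$
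show that $C[1/X]=A[1/X][v]$, which is a polynomial ring over a UFD. They also show that the two-dimensional ring $C/XC$ is a quotient of the two-dimensional domain $k[T,u,v]/(u^p+Tv^{2p^2})$. So these two rings coincide, and $X$ is prime in $C$. The claim follows from Nagata's criterion for factoriality.
\end{example}

\end{document}
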